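\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\trel}{t_{\mathrm{rel}}}

\begin{document}

\title{Ising model crystals: the monolayer barrier stops ripening}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Ising model, Kawasaki dynamics, Facets, Nucleation}

\begin{abstract}
We consider the low-temperature Ising lattice gas in dimension $d\ge3$, in a box of side $L$ with vapour boundary conditions. For every density between those of the vapour and the solid, we prove that the Kawasaki dynamics has relaxation time at least $\exp(L^{d-2}/(\log L)^C)$, even if particles may jump arbitrarily far. We also show that rectangular crystals with sides at least $R$, however unequal, coexist and keep their shapes for a time $\exp(cR^{d-2})$. The obstruction is the creation of a monolayer on a facet.
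\end{abstract}

\maketitle

\section{Introduction: Ripening of crystals in the Ising model}

Put more particles into a box than the Ising vapour can hold. In equilibrium the excess forms one crystal, whose macroscopic shape is given by the Wulff construction \cite{B,CP}. At low temperature and in dimension $d\ge3$ this shape has facets, and a facet can advance only by acquiring a new atomic layer. Monolayers on facets were studied in \cite{BSS} for the Solid-on-Solid model. Ioffe and Shlosman \cite{IS1,IS2} coupled such a surface to two ideal bulk phases and proved that, as particles are added, monolayers appear by jumps and already at macroscopic size.

These are statements about equilibrium. A jump signals a free energy barrier, so one may ask whether a real crystal, evolving at fixed particle number, reaches equilibrium in any reasonable time.

For the Kawasaki dynamics in a box of side $L$, the relaxation time is of order $L^2$ under high-temperature mixing conditions \cite{LY,CM}. Cancrini, Cesi and Martinelli \cite{CCM} proved that it never exceeds $\exp(CL^{d-1})$, and that it is exponentially large in the coexistence region for $d=2$ with \emph{free} boundary conditions. There the droplet sits in a corner and must cross a macroscopic barrier to reach another one. With \emph{vapour} boundary conditions the walls do not attract the crystal, and this barrier is absent. The classical theory of Lifshitz and Slyozov \cite{LS} then gives polynomial time scales: for instance, large droplets consume those of size $R$ in a time of order $R^3$. For the non-conservative dynamics with pure boundary conditions, polynomial mixing was recently proved in $d=2$ \cite{GG}.

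Crystal physics suggests that facets change this picture. Burton, Cabrera and Frank \cite{BCF} identified the nucleation of a layer as the limiting step in the growth of a perfect facet. Mullins and Rohrer \cite{MR} and Combe, Jensen and Pimpinelli \cite{CJP} argued that it should prevent a faceted crystal from changing its shape. A rigorous analysis of three-dimensional Kawasaki droplets exists in the limit of vanishing temperature, for droplets of bounded size \cite{HNOS}. At fixed temperature and with vapour boundary conditions, we know of no superpolynomial lower bound on the relaxation time.

In this paper we prove such a bound, with the exponent predicted by nucleation theory up to logarithms. It holds for the Ising model itself, in all dimensions $d\ge3$ and throughout the coexistence interval.

\section{Informal description of the main result}

Take $d=3$. A crystal of size $R$ is in balance with a vapour whose chemical potential exceeds the coexistence value by $h\sim\beta/R$. A monolayer of side $r$ on one of its facets costs about $\beta r$ and gains about $hr^2$. So the facet is protected by a barrier of order $\beta^2/h\sim\beta R$. We establish two consequences.

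\textbf{I. Slow relaxation.} At every density in the coexistence interval, the relaxation time in a cube of side $L$ is at least $\exp(L/(\log L)^C)$.

\textbf{II. No ripening.} Separated rectangular crystals with sides at least $R$ keep their shapes for a time $e^{cR}$. The large ones do not consume the small ones, and none of them moves towards the Wulff shape.

A barrier $e^{-cL}$ has to be detected inside an ensemble of total weight $e^{-cL^2}$, and the rounded parts of the crystal are not understood to this precision. We avoid them in two ways. To bound the weight of a growing monolayer, we hand it over to an independent flat interface, where its cost can be computed (Sections 5 and 6). To bound $h$ at every value of the particle number, we translate a piece of the crystal rigidly, so that the unknown surface terms cancel (Section 7).

The exchange of clusters between two independent samples goes back to \cite{vdB,Sh}. The estimate for the flat interface is a form of reflection positivity \cite{FL}; see \cite{SV,AGP} for its use on interfaces. We also use a reflection comparison in the spirit of \cite{vB}.

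\section{The model}

Fix $d\ge3$. A configuration is a finite set $\sigma\subset\Z^d$ of occupied sites, and $\partial\sigma$ is the set of nearest neighbour edges with exactly one endpoint in $\sigma$. Put $q=e^{-2\beta}$. For finite $\Lambda$, the Ising measure with vapour (minus) boundary conditions is
\[
\mu(\sigma)\propto q^{|\partial\sigma|},\qquad \sigma\subset\Lambda .
\]
Let $\mu_N=\mu(\,\cdot\mid|\sigma|=N)$, and let $Z_N(\mathcal E)$ be the sum of $q^{|\partial\sigma|}$ over $\sigma\in\mathcal E$ with $|\sigma|=N$. With $m^*$ the spontaneous magnetization, the densities of the two phases are $\rho_v=(1-m^*)/2$ and $\rho_s=(1+m^*)/2$.

An \emph{exchange dynamics} is a continuous time Markov chain, reversible for $\mu$, in which a jump moves one particle to an empty site of $\Lambda$ and has rate $c(\sigma,\sigma')\le1$. The Kawasaki dynamics is the nearest neighbour case. The relaxation time at particle number $N$ is
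\[
\trel=\sup_f\frac{\operatorname{Var}_{\mu_N}f}{\frac12\sum_{\sigma,\sigma'}\mu_N(\sigma)c(\sigma,\sigma')(f(\sigma')-f(\sigma))^2}.
\]

We use contours in dimensions $n=d$ and $n=d-1$. Two edges \emph{touch} if their dual faces intersect. A \emph{contour} is a connected set $\gamma$ of edges which is the edge boundary of a finite set $\inte\gamma$; it \emph{encloses} the sites of this set. The contours of $\sigma$ are the components of $\partial\sigma$. We have
\[
|\inte\gamma|\le|\gamma|^{n/(n-1)}\le|\gamma|^2,
\]
and at most $C^k$ contours with $k$ edges enclose a given site. By the Peierls argument, the $\mu$-probability that given contours are all present is at most $\prod q^{|\gamma|}$. The \emph{inner boundary} of a set consists of its sites that have a neighbour outside it. Distances are in the sup norm.

Throughout, $\beta\ge\beta_0(d)$ is large. The letter $\delta$ denotes positive quantities that depend only on $d$ and $\beta$ and tend to zero as $\beta\to\infty$.

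\begin{lem}\label{enclosed}
Suppose a random collection of contours contains any given family with probability at most $\prod q^{|\gamma|/d}$. Let $Y$ count the sites of a finite set $B$ that are enclosed by its members with at most $s$ edges. Then, for a suitable $\delta$,
\[
\mathbb P(Y\ge\delta|B|)\le e^{-\delta|B|/2s}.
\]
\end{lem}

\begin{proof}
For these contours $|\inte\gamma|\le s|\gamma|$. Expanding the product over contours gives
\[
\mathbb Ee^{Y/s}\le\exp\sum_{|\gamma|\le s}q^{|\gamma|/d}\big(e^{|B\cap\inte\gamma|/s}-1\big)\le\exp\Big(\frac{|B|}s\sum_{\gamma:\,0\in\inte\gamma}(eq^{1/d})^{|\gamma|}\Big).
\]
Let $\delta$ be twice the last sum.
\end{proof}

\section{Volume order estimates}

In this section $\Lambda=\{1,\dots,L\}^d$ and $\lambda=\log L$. We use a standard low-temperature fact \cite[Chapter 5]{FV}. In a box with sides at most $L$ and with empty (occupied) boundary conditions, the number of particles has variance $O(L^d)$, and its mean is $\rho_v$ (respectively $\rho_s$) times the volume, up to $O(L^{d-1})$.

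Call a contour \emph{small} if it has at most $\lambda^2$ edges. Let $\Gamma$ be the union of the other contours of $\sigma$, and let $\Omega$ be the configuration with $\partial\Omega=\Gamma$. Then $\sigma$ and $\Omega$ agree at the sites not enclosed by small contours.

\begin{lem}\label{typical}
Fix $\zeta>0$. For large $L$, with $\mu$-probability at least $1-e^{-\lambda L^{d-1}}$, the following hold for all boxes $B\subset\Lambda$.
\begin{itemize}
\item[(T1)] $|\Gamma|\le\lambda^2L^{d-1}$.
\item[(T2)] If $|B|\ge\lambda^5L^{d-1}$, small contours enclose at most $\delta|B|$ sites of $B$.
\item[(T3)] $\rho_v|B|-\zeta L^d\le|\sigma\cap B|\le\rho_s|B|+\zeta L^d$.
\item[(T4)] At most $\rho_v|B|+\zeta L^d$ sites of $B$ lie in occupied clusters of size at most $L^{d-1}$. The same bound holds for empty clusters of size at most $\lambda^4$.
\end{itemize}
\end{lem}

We call such configurations \emph{typical}.

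\begin{proof}
The Peierls bound gives $\mu(e^{|\Gamma|})\le2$, hence (T1). Property (T2) follows from Lemma \ref{enclosed}.

Tile $B$, up to a negligible part, by cubes of side $\lceil\lambda^5\rceil$. Given the configuration outside a tile, its expected density lies between $\rho_v-o(1)$ and $\rho_s+o(1)$, by the FKG inequality. Azuma's inequality gives (T3), with failure probability $\exp(-cL^d/\lambda^{5d})$.

Next, reveal in a tile the occupied clusters that meet its inner boundary. The rest of the tile has empty boundary conditions, so its expected density is at most $\rho_v$. Azuma's inequality now bounds the number of sites in occupied clusters of size at most $\lambda^4$, since only $o(L^d)$ sites are within distance $\lambda^4$ of the boundary of a tile. Empty clusters are treated in the same way, as $1-\rho_s=\rho_v$.

Finally, an occupied cluster of size $k\in(\lambda^4,L^{d-1}]$ has a connected outer boundary with at least $k^{(d-1)/d}>\lambda^2$ edges. These boundaries are disjoint subsets of $\Gamma$. By (T1), such clusters contain at most $L^{(d-1)/d}|\Gamma|=o(L^d)$ sites.
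\end{proof}

\begin{lem}\label{bern}
Let $S$ be a sum of $n$ independent Bernoulli variables with parameters in $[p,1-p]$. There is $C=C(p)$ such that, for $1\le u\le n/C$ and all integers $y\le\mathbb ES+u$,
\[
\mathbb P(S=y-1)\le e^{Cu/n}\,\mathbb P(S=y).
\]
If also $y\ge\mathbb ES$, then $\mathbb P(S=y)\ge e^{-2Cu^2/n}/(n+1)$.
\end{lem}

\begin{proof}
The law of such a sum is log-concave, and its modes differ from its mean by less than one \cite{Da}. Tilting by $e^{CuS/n}$ gives another such sum, with mean at least $\mathbb ES+u+1$. So the tilted probabilities increase up to $y$, which is the first claim. For the second, apply the first repeatedly, starting from a mode.
\end{proof}

\section{A flat reference interface}

Let $D$ be a cube and $H$ a coordinate half-space. Planes and edges parallel to the boundary of $H$ are called \emph{horizontal}, and so are the $(d-1)$-dimensional contours in these planes. Two horizontal contours are \emph{neighbours} if their interiors intersect or are joined by an edge of $\Z^d$. In a configuration $\eta$, a site is \emph{wrong} if it is occupied and in $H$, or empty and outside $H$. Let $C_x$ be the cluster of wrong sites in $D$ that contains $x$; it is empty if $x$ is not wrong.

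\begin{lem}\label{ref}
There is an Ising measure $\mathbf P$, at inverse temperature $\beta$, on a finite graph containing $D$ and its neighbours, in which each particle carries an activity $e^{\pm1/|D|}$, with the following properties.
\begin{itemize}
\item[(R1)] $\mathbf P(B\subset\partial\eta)\le q^{|B|/d}$ for every set $B$ of horizontal edges.
\item[(R2)] There is an event $\mathcal G$ with $\mathbf P(\mathcal G)\ge9/10$ and $\mathbf E(|C_x|;\mathcal G)\le\delta$ for all $x\in D$.
\end{itemize}
\end{lem}

\begin{proof}
Say $H=\{x_d\ge1\}$. Take the graph $(\Z/n\Z)^{d-1}\times\{-m+1,\dots,m\}$, occupied below and empty above, with weights
\[
q^{|\partial\eta|}\exp\big\{(|\eta\setminus H|-|\eta\cap H|)/|D|\big\}.
\]
Here $m$ is fixed so that $D$ and its neighbours fit, and $n$ will be large.

For (R1) it suffices to prove the bound $q^{|B|}$ when all edges of $B$ are parallel to one horizontal axis. Along that axis the partition function is $\operatorname{Tr}(MK)^n$. Here $M$ is diagonal and positive, $K=\prod_y(1+qF_y)$ is positive definite, and $F_y$ flips the site $y$ of the cross-section. Requiring an edge to be in $\partial\eta$ replaces $1+qF_y$ by $qF_y$, which is entrywise at most $qF_y(1+qF_y)$. The flips commute with $K$. So the weight of the event is at most
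\[
q^{|B|}\operatorname{Tr}\prod_{i=1}^n(TU_i),\qquad T=K^{1/2}MK^{1/2}\ge0,
\]
with unitary $U_i$. By H\"older's inequality for Schatten norms, the trace is at most $\operatorname{Tr}T^n$. This proves (R1).

Consider the horizontal edges of $\partial\eta$ in the plane $x_d=k$. By (R1), with probability tending to one as $n\to\infty$, each of their components has at most $(\log n)^2$ edges. The components are then contours, and $\eta$ takes a single value, the \emph{sea value}, at the sites they do not enclose. By Lemma \ref{enclosed}, with probability tending to one these sites fill at least $3/4$ of the plane.

Let $k\ge1$, and let $Y$ be the occupied fraction of the plane. Switch off the field in this plane. By FKG, the resulting measure is dominated by one which is invariant under reflection in the plane combined with the exchange of particles and holes. (Occupy all sites below height $2k-m$, and make the field positive at all heights below $k$.) Hence it gives $\{Y\le1/2\}$ probability at least $1/2$. Switching the field back on,
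\[
\mathbf P(Y\ge3/4)\le2\exp\big(-n^{d-1}/4|D|\big)\to0 .
\]
So the sea is empty in the planes $k\ge1$ and, by symmetry, occupied in the planes $k\le0$, with probability tending to one. Let $\mathcal G$ be this event.

On $\mathcal G$ every wrong site is enclosed by a horizontal contour. If $y\in C_x$, there is a chain of distinct neighbouring contours, the first enclosing $x$ and the last enclosing $y$. By (R1),
\[
\mathbf E(|C_x|;\mathcal G)\le\sum_{j\ge1}\Big((2d+1)\sum_{\gamma:\,0\in\inte\gamma}|\gamma|^2q^{|\gamma|/d}\Big)^j\le\delta .\qedhere
\]
\end{proof}

\section{Estimates in the restricted ensemble}

In this section $\Lambda$ is any finite set. Let $r$ be an integer and put
\[
V=r^{d-1},\qquad \ell=Ar,\qquad C_1=5^d+1,\qquad c_1=\frac1{100d^2(d+1)},\qquad A=10dC_1/c_1 .
\]
Fix a family of boxes at mutual distances greater than $5\ell$. These are the places where crystals are allowed. Let $U$ be the complement of their union. A cluster of $\sigma\cap U$ is \emph{marked} if it is adjacent to a box or has more than $V/8d$ sites. Let $X=X(\sigma)$ be the union of the marked clusters, and set
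\[
\cA=\{|X\cap\Delta|\le V\text{ for all cubes $\Delta$ of side }\ell\},\qquad
\cB_\Delta=\cA\cap\{|X\cap\Delta|\ge V/2\}.
\]
The event $\cA$ is decreasing and depends only on $\sigma\cap U$. Adding a particle enlarges $X$ by at most $1+V/4\le V/2$ sites. Hence \emph{an exchange dynamics can leave $\cA$ only from one of the sets $\cB_\Delta$.}

\begin{prop}\label{barrier}
For $\beta\ge\beta_0(d)$, $r\ge r_0(d)$, and all $N$ and $\Delta$,
\[
Z_N(\cB_\Delta)\le e^{-c_1\beta r^{d-2}}\,S,\qquad\text{where } S=\sum_{0\le j\le C_1V}Z_{N-j}(\cA).
\]
\end{prop}

\begin{proof}
\textsc{Step 1. Localization.} Let $\Delta_i$ be the $i$-neighbourhood of $\Delta$, and let $D=\Delta_{2\ell}$. This cube has side $5\ell$, so $|X\cap D|\le5^dV$ on $\cA$. It meets at most one box $Q$; put $Q=\emptyset$ if there is none. The set $D\setminus Q$ is covered by at most $2d$ coordinate half-spaces disjoint from $Q$. On $\cB_\Delta$, one of these half-spaces $H$ and one $i\in\{1,\dots,\ell\}$ satisfy
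\begin{equation}\label{loc}
|X\cap\Delta\cap H|\ge V/4d,\qquad |X\cap(\Delta_i\setminus\Delta_{i-1})|\le5^dV/\ell .
\end{equation}
At the price of a factor $2d\ell$ we fix $H$ and $i$. Write $\cB$ for the part of $\cB_\Delta$ where \eqref{loc} holds, and put $\Pi=H\cap\Delta_i\subset U$.

\textsc{Step 2. Transfer to the flat interface.} Let $B$ be a set of horizontal edges with both endpoints in $\Pi$. Let $\mathcal E_B$ consist of those $\sigma\in\cA$ for which each edge of $B$ has one endpoint in $X$ and the other one empty. We claim that, with $z=6e^{-\beta/d}$,
\begin{equation}\label{transfer}
Z_N(\mathcal E_B)\le2e\cdot e^{8dC_1\beta V/\ell}\,z^{|B|}\,S .
\end{equation}

Let $\eta$ have the law $\mathbf P$ of Lemma \ref{ref}. Colour a site of $D$ red if it is in $\sigma\setminus\eta$, and blue if it is in $\eta\setminus\sigma$. Open each edge that joins two sites of the same colour with probability $1-q^2$, independently, and close all other edges. Let $\omega$ be the set of open edges.

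Suppose $K$ is a union of red open clusters that avoids the inner boundary of $D$. Moving the particles of $K$ from $\sigma$ to $\eta$, with $\omega$ fixed, changes the weight of $(\sigma,\eta,\omega)$ only through the activities, so by a factor of at most $e$. Indeed, an edge inside $K$, or from $K$ to an uncoloured site, contributes the same factor before and after. An edge from $K$ to a coloured site outside $K$ is closed and contributes $q^2$ in both cases: as a closing probability if the colours agree, and as an edge of both $\partial\sigma$ and $\partial\eta$ if they differ.

Let $P$ be the union of the clusters of $(Q\cap D)\setminus\eta$ that meet the inner boundary of $Q$. Call $\eta$ \emph{good} if $|P|\le V$ and at least half of the edges of $B$ have no endpoint in $\eta$. By (R2),
\[
\mathbf E(|P|;\mathcal G)\le2d(5A)^{d-1}\delta V,
\]
and the expected number of edges of $B$ meeting $\eta$, on $\mathcal G$, is at most $2\delta|B|$. So $\eta$ is good with probability at least $1/2$ when $\beta$ is large.

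Take $\sigma\in\mathcal E_B$ and a good $\eta$, and put $K_0=(X\cap D)\cup P$. Then $|K_0|\le C_1V$. Moreover, a red site $y$ adjacent to $K_0$ belongs to $K_0$. If $y\in U$, it is occupied in $\sigma$ and adjacent to $X$ or to $Q$, so $y\in X$. If $y\in Q$, it is empty in $\eta$ and adjacent to $P$ or to $U$, so $y\in P$.

One of the shells $\Delta_{i'}\setminus\Delta_{i'-1}$, $\ell\le i'<2\ell$, contains at most $C_1V/\ell$ sites of $K_0$. With probability at least $q^{4dC_1V/\ell}$ all edges at these sites are closed. In that case let $K$ be the union of the open clusters of the red endpoints of $B$. It lies in $K_0\cap\Delta_{i'}$. Move $K$ from $\sigma$ to $\eta$.

The configuration $\sigma\setminus K$ is in $\cA$ and has lost at most $C_1V$ particles. At least half of $B$ lies in $\partial(\eta\cup K)$, an event of $\mathbf P$-probability at most $2^{|B|}q^{|B|/2d}$ by (R1). The map is at most $3^{|B|}$-to-one, because $K$ is determined by $\omega$ and the list of red endpoints. This proves \eqref{transfer}.

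\textsc{Step 3. Horizontal contours.} Put $X'=X\cap\Pi$. Let $\mathcal I(\sigma)$ be the collection of contours of the horizontal sections of $X'$ that enclose a site of $X'$. They are edge-disjoint, and their interiors cover $X'$. An edge of such a contour with both endpoints in $\Pi$ joins $X$ to an empty site. By \eqref{loc}, at most $2d\,5^dV/\ell$ of their edges leave $\Pi$. Since $z^{-1}\le e^\beta$, \eqref{transfer} and the choice of $A$ give, for every family $\mathcal F$ of contours,
\begin{equation}\label{family}
Z_N\big(\cB,\ \mathcal F\subset\mathcal I\big)\le M\prod_{\gamma\in\mathcal F}z^{|\gamma|},\qquad M=2e\cdot e^{c_1\beta r^{d-2}}S .
\end{equation}
In particular, the part of $\cB$ where some contour of $\mathcal I$ has more than $r^{d-2}$ edges has weight at most $M|\Pi|e^{-\beta r^{d-2}/2d}$. From now on we consider only contours with $|\gamma|\le r^{d-2}$. They satisfy $|\inte\gamma|\le r|\gamma|$.

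A component of $X'$ that misses the inner boundary of $\Pi$ is a whole marked cluster and is not adjacent to a box. So it has more than $V/8d$ sites, and there are at most $8d\,5^d$ such components. Let $\mathcal R$ consist of the inner boundary of $\Pi$ and one site from each of them. The number of possible sets $\mathcal R$ is polynomial in $r$, so we may fix it. Note that $|\mathcal R|\le C(d)V$.

\textsc{Step 4. An exponential moment.} Put $\theta=\beta/(4d(d+1)r)$. We have
\[
e^{\theta|X'|}\le\sum_{\mathcal J\subset\mathcal I}\ \prod_{\gamma\in\mathcal J}\big(e^{\theta|\inte\gamma|}-1\big).
\]
Every site of $X'$ is connected to $\mathcal R$ within $X'$. So $\mathcal I$ has a spanning forest in which the roots enclose sites of $\mathcal R$ and each child is a neighbour of its parent. Given $\mathcal J$, call its members \emph{selected}, and keep only them and their ancestors. This gives a forest all of whose leaves are selected.

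Give such a forest the weight $\prod z^{|\gamma|}$ over all its vertices, times $\prod(e^{\theta|\inte\gamma|}-1)$ over the selected ones. Let $T_n$ be the total weight of trees of this kind with at most $n$ generations whose root encloses a given site; thus $T_0=0$. The sets of subtrees that can hang from a root $\gamma$ have total weight at most $\exp\{(2d+1)|\inte\gamma|T_n\}$. The empty set is allowed only if $\gamma$ is selected. Therefore
\[
T_{n+1}\le\sum_{\gamma:\,0\in\inte\gamma}z^{|\gamma|}\Big(e^{(\theta+(2d+1)T_n)|\inte\gamma|}-1\Big).
\]
If $T_n\le\theta$, the exponent is at most $(2d+2)\theta r|\gamma|=\beta|\gamma|/2d$, and so
\[
T_{n+1}\le(2d+2)\,\theta\sum_{\gamma:\,0\in\inte\gamma}|\gamma|^2\big(6e^{-\beta/2d}\big)^{|\gamma|}\le\delta\theta .
\]
By induction this holds for all $n$. All forests together thus weigh at most $e^{\delta\theta|\mathcal R|}$, which is at most $e^{\theta V/8d}$ for large $\beta$.

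Since $|X'|\ge V/4d$ on $\cB$, \eqref{family} bounds the weight of the configurations under consideration by $Me^{-\theta V/8d}\le Me^{-3c_1\beta r^{d-2}}$. The factors polynomial in $r$ are absorbed when $r\ge r_0(d)$.
\end{proof}

\section{The supersaturation}

To use Proposition \ref{barrier} at a prescribed $N$, we must show that $Z_{N-j}(\cA)$ is not much larger than $Z_N(\cA)$. This is a bound of Gibbs--Thomson type on the chemical potential.

Return to $\Lambda=\{1,\dots,L\}^d$ and $\lambda=\log L$. Fix $\varepsilon>0$ and let
\[
\rho_v+\varepsilon\le N/L^d\le\rho_s-\varepsilon,\qquad N=(\rho_v+m^*\varphi)L^d .
\]
Then $\varepsilon\le\varphi\le1-\varepsilon$. Define $\cA$ by the single box
\[
Q=\Lambda\cap\{x_d\le(\varphi+\varepsilon/4)L\}
\]
and any $r\in[\sqrt L,L/\lambda]$. Fix $\zeta$ small compared with $\varepsilon$, and let $L$ be large. Constants may now depend on $d,\beta,\varepsilon$, but in $\lambda^C$ the exponent depends only on $d$. It may increase from line to line.

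On $\cA$ there are $O(L^d/r)$ marked sites. The other particles outside $Q$ lie in clusters of $\sigma$ of size at most $L^{d-1}$. By (T4), a typical $\sigma\in\cA$ satisfies
\begin{equation}\label{vapour}
|\sigma\cap B|\le\rho_v|B|+2\zeta L^d\qquad\text{for all boxes }B\subset\Lambda\setminus Q .
\end{equation}

\begin{lem}\label{mass}
We have $\mu(\cA,|\sigma|=N)\ge e^{-CL^{d-1}}$ and $\mu_N(\cA)\le2/3$.
\end{lem}

\begin{proof}
Split $\Lambda$ into its lowest $\lfloor\varphi L\rfloor$ layers, the rest of $Q$, and $\Lambda\setminus Q$. With probability at least $e^{-CL^{d-1}}$, the inner boundary of the first box is occupied and those of the other two are empty. Given this, with probability at least $1/2$ there are no marked clusters and each box contains its mean number of particles up to $O(L^{d-1})$. Then $|\sigma|$ differs from $N$ by some $j=O(L^{d-1})$, and $Q$ has at least $cL^d$ occupied and $cL^d$ empty sites.

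We can correct $|\sigma|$ by changing $j$ sites of $Q$ in at least $\binom{\lfloor cL^d\rfloor}{j}$ ways. Each result has at most $\binom{L^d}{j}$ preimages, and the weight drops by a factor of at most $q^{-2dj}$. This proves the first bound.

Let $Q^*,\cA^*$ be the mirror images of $Q,\cA$ in the middle horizontal plane of $\Lambda$. Then $|Q\cap Q^*|\le(\varphi-\varepsilon/2)L^d$. By \eqref{vapour} and (T3), a typical $\sigma\in\cA\cap\cA^*$ has
\[
|\sigma|\le\rho_vL^d+m^*|Q\cap Q^*|+5\zeta L^d<N .
\]
By the first bound and Lemma \ref{typical}, $\mu_N(\cA\cap\cA^*)\to0$. Since $\mu_N(\cA)=\mu_N(\cA^*)$, the second bound follows.
\end{proof}

The next lemma adds particles to the crystal at a small cost per particle. Put
\[
b=\lfloor L/\lambda^4\rfloor,\qquad w=\lceil\lambda^3\rceil,\qquad t=\lceil\lambda^{5d}\rceil,\qquad a=tb^{d-1}.
\]
Thus $\lambda^5L^{d-1}\le a\le\lambda^CL^{d-1}$. Let $Q^\circ$ be the set of sites at distance greater than $2\zeta L$ from the complement of $Q$.

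\begin{lem}\label{shift}
Let $\mathcal S$ be a set of typical configurations $\sigma\in\cA$ with $\big||\sigma|-N\big|\le\zeta L^d$. Let $\mathcal S^+$ consist of all $\sigma'$ that agree outside $Q^\circ$ with some $\sigma\in\mathcal S$ for which $a/8d\le|\sigma'|-|\sigma|\le2a$. Then
\[
\mu(\mathcal S)\le\exp(\lambda^CL^{d-2})\,\mu(\mathcal S^+).
\]
\end{lem}

\begin{proof}
\textsc{Step 1. Both phases are present.} Let $W\subset Q$ be a box tiled by cubes of side $b$, at distance at least $3\zeta L$ from the complement of $Q$, with $|Q\setminus W|\le7d\zeta L^d$. For $\sigma\in\mathcal S$, \eqref{vapour} and (T3) give
\[
|\sigma\cap Q|=\rho_v|Q|+m^*\varphi L^d+O(\zeta L^d),
\]
with an absolute constant in the error term. So the numbers of occupied and of empty sites in $W$ both exceed $\rho_v|W|$ by at least $m^*\varepsilon L^d/10$. A site enclosed by a small contour lies in a cluster of size at most $\lambda^4$. Hence, by (T4), both $\Omega\cap W$ and $W\setminus\Omega$ have at least $cL^d$ sites.

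By the isoperimetric inequality in a cube and (T1), the sum of $\min(|B\cap\Omega|,|B\setminus\Omega|)$ over the tiles $B$ is at most $Cb|\Gamma|=o(L^d)$. So $\Omega$ has density at least $3/4$ in some tile and at most $1/4$ in another. Changing one coordinate at a time, we find two tiles in a common row whose densities differ by at least $1/2d$. Let $e$ be the unit vector pointing from the denser tile to the other.

\textsc{Step 2. The piece to be shifted.} Choose a random box $P$ as follows. Its two ends, perpendicular to $e$, are at independent uniform positions in the two tiles. Its cross-section is that of the tiles, enlarged on every side by a uniform integer in $[0,b/\lambda]$. Put
\[
\Sigma_1=(P-te)\setminus P,\qquad\Sigma_2=P\setminus(P-te).
\]
The difference $|\Omega\cap\Sigma_1|-|\Omega\cap\Sigma_2|$ is at most $(1+o(1))a$, and its mean is at least $(1/2d-o(1))a$. So it exceeds $a/4d$ with probability at least $1/5d$.

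Let $\Gamma_0$ be the set of edges of $\Gamma$ within distance $20t$ of the boundary of $P$. A given edge is that close with probability $O(t\lambda/b)$. By (T1) and Markov's inequality we can therefore fix $P$, as a function of $\Omega$, with length at least $10t$ and
\begin{equation}\label{choice}
a/4d\le|\Omega\cap\Sigma_1|-|\Omega\cap\Sigma_2|\le3a/2,\qquad|\Gamma_0|\le\lambda^CL^{d-2}.
\end{equation}

\textsc{Step 3. The shift.} Let $P^+$ and $P^-$ be obtained by enlarging and shrinking $P$, by $w$ on the sides and by $3t$ at the ends. Put
\[
\mathcal Z=P^+\setminus P^-,\qquad\mathcal Z'=P^+\setminus(P^-+te).
\]
Erase from $\sigma$ the small contours contained in $\mathcal Z$, and call the result $\sigma_0$. The configurations with the same $\sigma_0$ form a \emph{class}; they share $\Omega$ and $P$. Define
\[
\sigma_1=(\sigma_0\setminus P)\cup\big((\sigma_0+te)\cap P\big).
\]
Define $\Omega'$ from $\Omega$ by the same formula, and let $\Gamma'=\partial\Omega'$.

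A small contour of $\sigma_0$ either reaches $P^-$, and is then translated by $te$, or reaches the complement of $P^+$, and is left in place. These contours and $\Gamma'$ make up $\partial\sigma_1$. An edge from $x\in P$ to the complement of $P$ can be in $\Gamma'\setminus\Gamma$ only if $\Gamma$ has an edge between $x-te$ and $x$. Hence
\[
|\partial\sigma_1|\le|\partial\sigma_0|+Ct|\Gamma_0|,\qquad|\Gamma_0'|\le Ct|\Gamma_0|,
\]
where $\Gamma_0'$ is the part of $\Gamma'$ within distance $10t$ of the boundary of $P$.

The \emph{images} of the class are obtained from $\sigma_1$ by adding small contours that are contained in $\mathcal Z'$ and touch neither each other nor $\partial\sigma_1$. The class has total weight $q^{|\partial\sigma_0|}\Xi$ and its images have total weight $q^{|\partial\sigma_1|}\Xi'$, where $\Xi$ and $\Xi'$ are partition functions of small contours in $\mathcal Z$ and $\mathcal Z'$.

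\textsc{Step 4. Comparison of weights.} By the cluster expansion \cite{KP}, $\log\Xi$ is a sum of weights $\Phi$ of clusters of admissible contours. The sum of $|\Phi|e^{\text{size}}$ over clusters containing a given site is at most $1$. Discarding clusters with more than $w/10$ edges and grouping the others by their lexicographically first site, we get
\[
\log\Xi=\sum_{x\in P^+}\phi(x)+o(1),\qquad|\phi|\le1 .
\]
Here $\phi(x)$ depends, in a translation covariant way, only on $\mathcal Z$ and $\partial\sigma_0$ within distance $w/5$ of $x$. The same holds for $\Xi'$, with terms $\phi'$.

If $x$ is within $w/4$ of $P^-$, then $\phi'(x+te)=\phi(x)$. If $x$ is within $w/4$ of the complement of $P^+$, then $\phi'(x)=\phi(x)$. The remaining sites are equally numerous in the two sums. At these sites $\phi$ and $\phi'$ take one and the same constant value, except within distance $w/5$ of $\Gamma_0$ and $\Gamma_0'$ respectively. Thus
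\[
|\log\Xi-\log\Xi'|\le Cw^d\big(|\Gamma_0|+|\Gamma_0'|\big)+o(1)\le\lambda^CL^{d-2}.
\]

\textsc{Step 5. Counting.} On $\Sigma_1\cup\Sigma_2$ we have $\sigma_0=\Omega$, so $|\sigma_1|-|\sigma_0|$ is the difference in \eqref{choice}. The sites enclosed by erased or added contours lie either within $2w$ of the sides of $P$, or in two slabs of volume at most $20a$ around its ends. The first region has $O(wLb^{d-2})=o(a)$ sites. In the slabs, the erased contours enclose at most $\delta a$ sites, by (T2). By the Peierls bound and Markov's inequality, the same is true of the added contours for at least half of the weight of the images. For large $\beta$ these images belong to $\mathcal S^+$.

Finally, an image determines its class once $P$, $e$, $\Gamma_0$ and $\Gamma_0'$ are given. Indeed, the added contours are its small contours contained in $\mathcal Z'$ and disjoint from $\Gamma_0'$. Erasing them gives $\sigma_1$. This determines $\sigma_0$ outside $\Sigma_2$, and $\Gamma_0$ determines the rest. There are at most $\exp(\lambda^CL^{d-2})$ choices of these data. Summing over classes proves the lemma.
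\end{proof}

\begin{prop}\label{potential}
There is $C_2=C_2(d)\ge1$ such that, for large $L$ and $0\le j\le L^{d-1}$,
\[
Z_{N-j}(\cA)\le2\exp\big(j\lambda^{C_2}/L\big)\,Z_N(\cA).
\]
\end{prop}

\begin{proof}
Let $E$ be the set of even sites of $\Lambda$ with $x_d\le\zeta L$. Given $\sigma\setminus E$, the sites of $E$ are occupied independently, with probabilities bounded away from $0$ and $1$. The event $\cA$ does not depend on them. Let $m(\sigma)$ be the conditional expectation of $|\sigma|$. By Hoeffding's inequality,
\begin{equation}\label{hoeff}
\mu\big(\big||\sigma|-m\big|\ge u\ \big|\ \sigma\setminus E\big)\le2e^{-2u^2/L^d}.
\end{equation}
A change of $\sigma$ inside $Q^\circ$ preserves $\cA$ and changes $m$ and $|\sigma|$ by the same amount. Put
\[
G(u)=\mu(\cA,\ N-u\le m\le N),\qquad p_N=\mu(\cA,|\sigma|=N),\qquad\xi=2e^{-\lambda L^{d-1}} .
\]
Let $2a\le u\le\zeta L^d/3$. Apply Lemma \ref{shift} to the configurations in $\cA$ with $N-u-a/8d\le m<N-u$. Those that fail its hypotheses have probability at most $\xi$, by Lemma \ref{typical} and \eqref{hoeff}. We obtain
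\[
G(u+a/8d)\le\big(1+e^{\lambda^CL^{d-2}}\big)G(u)+\xi .
\]
Iterating gives $G(u)\le\exp(\lambda^Cu/L)(G(2a)+\xi)$. For $u>\zeta L^d/3$ this inequality is trivial, since its right side exceeds one. By Lemma \ref{bern}, $G(2a)\le\exp(\lambda^CL^{d-2})p_N$. By Lemma \ref{mass}, $\xi\le p_N$. Hence there is $C_3=C_3(d)$ with
\[
G(u)\le\exp(\lambda^{C_3}u/L)\,p_N\qquad\text{for all }u\ge2a .
\]
Put $u_0=\lambda^{C_3+1}L^{d-1}$, increasing $C_3$ if necessary so that $u_0\ge2a$. By \eqref{hoeff},
\[
\mu(\cA,\ |\sigma|=N-j,\ m<N-u_0)\le\sum_{i\ge1}G\big((i+1)u_0\big)\,2e^{-i^2u_0^2/2L^d}\le p_N .
\]
If $m\ge N-u_0$, Lemma \ref{bern} shows that the conditional probability of $|\sigma|=N-j$ is at most $\exp(Cju_0/L^d)$ times that of $|\sigma|=N$. Adding the two contributions gives the claim with $C_2=C_3+2$.
\end{proof}

\section{Main result}

\begin{thm}\label{main}
For every $d\ge3$ there are $\beta_0$ and $C$, depending only on $d$, with the following property. Let $\beta\ge\beta_0$, $\varepsilon>0$ and $L\ge L_0(d,\beta,\varepsilon)$. Then for every $N$ with
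\[
\rho_v+\varepsilon\le N/L^d\le\rho_s-\varepsilon,
\]
every exchange dynamics of $N$ particles in $\{1,\dots,L\}^d$ satisfies
\[
\trel\ge\exp\Big(\frac{L^{d-2}}{(\log L)^C}\Big).
\]
\end{thm}

By the symmetry between particles and holes, the same bound holds for plus boundary conditions.

\begin{thm}\label{ripening}
For every $d\ge3$ there are $\beta_0$ and $C,c>0$, depending only on $d$, with the following property. Let $\beta\ge\beta_0$, $0<\varepsilon<1$ and $\varepsilon R\ge C$. Let $Q_1,\dots,Q_n$ be boxes in a finite set $\Lambda$, with all sides at least $R$ and mutual distances at least $\varepsilon R$. There is an initial law such that, for every exchange dynamics in $\Lambda$ and every $T>0$, with probability at least
\[
1-C(1+T)|\Lambda|^3\exp\big(-c\beta(\varepsilon R)^{d-2}\big)
\]
the following hold at all times in $[0,T]$.
\begin{itemize}
\item No crystal evaporates: each $Q_i$ contains at least $(\rho_s-\varepsilon)|Q_i|$ particles.
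\item No crystal grows, and no new one appears: among the clusters formed by the particles outside the boxes, those that are adjacent to a box or have more than $(\varepsilon R)^{d-1}$ sites occupy at most $C(\varepsilon R)^{d-1}$ sites of any cube of side $\varepsilon R$.
\end{itemize}
\end{thm}

\section{Proof of the main result}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\cA$ as in Section 7, with $r=\lfloor L/\lambda^{C_2+1}\rfloor$, and use its indicator as a test function. By Lemma \ref{mass} its variance is at least $\mu_N(\cA)/3$. The total jump rate is at most $L^{2d}$, and the dynamics leaves $\cA$ only from the sets $\cB_\Delta$, where $\Delta$ runs over at most $(2L)^d$ cubes. Propositions \ref{barrier} and \ref{potential} give
\[
\frac1{\trel}\le3L^{2d}\sum_\Delta\frac{Z_N(\cB_\Delta)}{Z_N(\cA)}
\le6L^{2d}(2L)^d(C_1V+1)\exp\Big(-c_1\beta r^{d-2}+\frac{C_1V\lambda^{C_2}}L\Big).
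\]
Since $V\lambda^{C_2}/L\le r^{d-2}/\lambda$, the right side is at most $\exp(-c_1\beta r^{d-2}/2)$ for large $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ripening}]
Put
\[
h=\frac{16d\beta}{\varepsilon R},\qquad r=\lfloor c_2\varepsilon R\rfloor,\qquad c_2=\min\Big(\frac1{6A},\frac{c_1}{32dC_1}\Big).
\]
Define $\cA$ by the boxes $Q_i$ and this $r$. The initial law is
\[
\nu(\sigma)\propto q^{|\partial\sigma|}e^{h|\sigma|}\,\mathbf 1_{\cA}(\sigma).
\]
Multiply the bound of Proposition \ref{barrier} by $e^{hN}$ and sum over $N$. Since $hC_1V\le c_1\beta r^{d-2}/2$, we get
\[
\nu(\cB_\Delta)\le(C_1V+1)\,e^{-c_1\beta r^{d-2}/2}.
\]

Given the configuration outside $Q=Q_i$, the law in $Q$ is an Ising measure with activity $e^h$, because $\cA$ imposes nothing there. Replacing its boundary condition by the occupied one changes probabilities by a factor of at most $e^{4\beta|\partial Q|}$. With occupied boundary conditions and $h=0$, the mean number of particles is at least $\rho_s|Q|$. So Jensen's inequality gives
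\[
\nu\big(|\sigma\cap Q|\le(\rho_s-\varepsilon)|Q|\big)\le e^{4\beta|\partial Q|-\varepsilon h|Q|}\le e^{-\beta R^{d-1}},
\]
where we used $|\partial Q|\le2d|Q|/R$.

Let $\mathcal O$ be the union of these events and of the at most $|\Lambda|\ell^d$ nonempty sets $\cB_\Delta$. Then $\nu(\mathcal O)\le C|\Lambda|\exp(-c\beta(\varepsilon R)^{d-2})$. The dynamics with the jumps out of $\cA$ suppressed is stationary under $\nu$, and its total jump rate is at most $|\Lambda|^2$. It visits $\mathcal O$ before time $T$ with probability at most $(1+T|\Lambda|^2)\nu(\mathcal O)$. Until such a visit it coincides with the original dynamics. Both assertions hold on $\cA\setminus\mathcal O$, since a cube of side $\varepsilon R$ is covered by boundedly many cubes of side $\ell$.
\end{proof}

\section{Conclusions}

The barrier behind the equilibrium jumps of \cite{IS1,IS2} is present in the Ising model itself, and it controls the conservative dynamics. At low temperature and in $d\ge3$ there is no polynomial relaxation anywhere in the coexistence interval. The Lifshitz--Slyozov time scale also fails for suitably prepared faceted crystals. Transport through the vapour plays no role in either statement, since the particles may jump any distance.

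We have not proved a matching upper bound. We expect $\log\trel$ to be of exact order $L^{d-2}$, while the upper bound of \cite{CCM} is of order $L^{d-1}$. Closing this gap requires ruling out deeper traps among all macroscopic shapes. Our proof is also confined to low temperatures. In $d=3$ the conclusions should persist up to the roughening temperature, where the free energy of a step vanishes, and should fail above it.

\end{document}
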